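\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{\rm\bfseries{Remark}}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\la}{\lambda}
\newcommand{\id}{\mathrm{id}}

\title[Knot surgery and the word problem]
{Knot surgery and the undecidability of smooth structures on a fixed $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is a closed topological $4$-manifold whose smooth structures
cannot be classified by any algorithm. Given a finitely presented group, we use
Fintushel--Stern knot surgery to turn each word $w$ into a symplectic
$4$-manifold $X_w$. These manifolds are all homeomorphic, and $X_w$ is
diffeomorphic to $X_{w'}$ if and only if $w=w'$ in the group.
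\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a torus with trivial normal bundle in a closed oriented smooth
$4$-manifold $X$. The knot surgery of Fintushel and Stern \cite{FS1} associates
to each knot $K$ a new manifold $X_K$, which is often an exotic copy of $X$. They
conjectured that for the $K3$ surface $X_K$ determines $K$, so that the smooth
structures on one topological manifold would be at least as complicated as knots.
Akbulut \cite{Ak} found that a knot and its mirror image give the same manifold,
and Akaho \cite{Ah} found further coincidences among composite knots.

Here we address the question behind this conjecture: how hard is it to classify
the smooth structures on a fixed $4$-manifold? We keep the knot fixed and vary the
torus. In this way we imbed the word problem of any finitely presented group into
the diffeomorphism problem for symplectic manifolds of a single homeomorphism type
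(Theorem~\ref{main}). It follows that there is a closed $4$-manifold which no
algorithm can recognize among its own exotic copies, that every computable
invariant misses infinitely many of these copies, and that every recursively
enumerable equivalence relation reduces to their classification
(Corollary~\ref{cor}). This is special to dimension four, since a closed manifold
of any other dimension has finitely many smooth structures \cite{KS}.

Markov \cite{Ma} proved that the diffeomorphism problem for arbitrary closed
$4$-manifolds is unsolvable; see \cite{Gr}, \cite{Tn} for recent refinements. In
those results the manifolds are distinguished by their fundamental groups, so they
give no information within a homeomorphism type. As far as we know, no
undecidability result within a homeomorphism type was available. Our fundamental
group is fixed, residually finite, and has solvable word problem. It is infinite,
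and we do not settle the simply connected case, or the conjecture of \cite{FS1}
for prime knots.

We begin by fixing conventions and stating the results that we will quote. Our
tori come with an identification $\nu T=S^1\times S^1\times D^2$ of a tubular
neighborhood. We call the second circle factor, pushed to $\partial \nu T$, the
{\it marked circle}. If $E_K$ is the exterior of $K$, then
$$X_K=(X-\nu T)\cup (S^1\times E_K),$$
where the first circle is glued to the factor $S^1$, the marked circle to the
meridian of $K$, and $\partial D^2$ to the longitude. The usual degree one map
$E_K\to S^1\times D^2$ gives a map $q:X_K\to X$ which is an isomorphism on
homology. We use $q$ to identify the homology groups.

Put $A(X)=H_2(X;\Z)/\mbox{torsion}$. For $b^+(X)>1$ we collect the Seiberg--Witten
invariants of all $Spin^c$ structures $\mathfrak s$ into an element
$$SW_X=\sum_{\mathfrak s} sw(\mathfrak s)\, e^{PD\, c_1(\mathfrak s)}\in \Z[A(X)],$$
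which is a diffeomorphism invariant up to sign. A {\it basic class} is an element
of $A(X)$ with nonzero coefficient. The following formula was proved in \cite{FS1}
for tori in cusp neighborhoods. In the generality stated, it is the gluing theorem
of \cite{T3} combined with the calculation of \cite{MT}.

\begin{thm}\label{FS}
If $b^+(X)>1$ and $[T]\neq 0$ in $A(X)$, then
$SW_{X_K}=\pm\, SW_X\cdot \Delta_K(e^{2[T]})$, where $\Delta_K$ is the symmetrized
Alexander polynomial.
\end{thm}

The first assertion of the next theorem is due to Taubes \cite{T1}. The second is
the adjunction inequality \cite{MST}, \cite{OS}, which holds for all
self-intersection numbers because symplectic manifolds have simple type \cite{T2}.

\begin{thm}\label{adj}
If $X$ is symplectic and $b^+(X)>1$, then $SW_X\neq0$. Moreover
$|\kappa\cdot\Sigma|+\Sigma\cdot\Sigma\le 2g-2$ for every basic class $\kappa$ and
every connected imbedded oriented surface $\Sigma$ of genus $g\geq1$.
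\end{thm}

Let $E(1)$ be the rational elliptic surface. The complement of a fiber in $E(1)$
is simply connected, so a fiber sum with $E(1)$ along a torus $R$ divides the
fundamental group by the normal closure of $\pi_1(R)$. If $R$ is symplectic then so
is the sum \cite{Go}. Knot surgery along a symplectic torus with a fibered knot
also gives a symplectic manifold \cite{FS1}.

Finally, let $\pi=\pi_1(X)$ and identify $\pi_2(X)$ with $H_2$ of the universal
cover. The equivariant intersection form is
$$\la(y,x)=\sum_{g\in\pi}(y\cdot gx)\,g\in\Z[\pi].$$
It satisfies $\la(gy,hx)=g\,\la(y,x)\,h^{-1}$. If $N\subset\pi$ is a normal
subgroup of finite index, we write $X_N$ for the corresponding cover and $\bar x$
for the image of $x$ in $A(X_N)$. The image of $\la(y,x)$ in $\Z[\pi/N]$ is
$\sum_{g\in\pi/N}(\bar y\cdot g\bar x)\,g$.

\section{Applications}

We first need to know that our surgeries preserve the homeomorphism type, although
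the fundamental groups will contain free groups. The use of a slice disk to build
the $s$-cobordism is modeled on \cite{Ki}.

\begin{thm}\label{homeo}
Suppose that $K$ is slice and that the marked circle of $T$ bounds a smoothly
imbedded disk in $X-\nu T$. Then $X_K$ is homeomorphic to $X$, and $q$ is a
homotopy equivalence.
\end{thm}

\begin{proof}
Let $U$ be the union of $\nu T$ and a neighborhood of the disk, and let $U_K$ be
the result of knot surgery on $U$. The exterior $Y\subset B^4$ of a slice disk is
a homology cobordism rel boundary from $E_K$ to $S^1\times D^2$. So
$$\mathcal W=(S^1\times Y)\cup\big((U-\nu T)\times[0,1]\big)$$
is a cobordism rel boundary from $U_K$ to $U$. The meridian normally generates
both $\pi_1(E_K)$ and $\pi_1(Y)$, and it bounds a disk in $U-\nu T$. Hence $U$,
$U_K$ and $\mathcal W$ all have fundamental group $\Z$, generated by the factor
$S^1$. In the universal cover $S^1\times Y$ becomes $\R\times Y$, and by excision
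the two relative homology groups of the cover are $H_*(Y,E_K)=0$ and
$H_*(Y,S^1\times D^2)=0$. Thus $\mathcal W$ is an $h$-cobordism. Since $Wh(\Z)=0$
and $\Z$ is a good group, it is a topological product \cite[Theorem 7.1A]{FQ}, and
$U_K$ is homeomorphic to $U$ rel boundary. In the same way $q:U_K\to U$ is an
isomorphism on $\pi_1$ and on the homology of the universal covers. Both maps
extend by the identity over $X-U$.
\end{proof}

Next we show that the smooth type of a knot surgery remembers the position of the
torus in $\pi_2$. Call a list $\mathcal T=(T_0,\dots,T_m)$ of disjoint tori in a
$4$-manifold $Z$ {\it admissible} if for each $j$:
\begin{itemize}
\item[(i)] $\pi_1(T_j)\to\pi_1(Z)$ is trivial, so that a lift of $T_j$ defines a
class $t_j\in\pi_2(Z)$;
\item[(ii)] the marked circle of $T_j$ bounds an imbedded disk in
$Z-\bigcup_i\nu T_i$;
\item[(iii)] $\la(y,t_j)=1$ for some $y\in\pi_2(Z)$.
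\end{itemize}
For an odd prime $p$ let $K(p)$ be the connected sum of the $(2,p)$ torus knot and
its mirror image. This knot is slice and fibered. Up to a unit,
$\Delta_{K(p)}(s^2)=\psi_p(s)^2$, where
$$\psi_p(s)=\frac{s^{2p}+1}{s^2+1}$$
is the $4p$-th cyclotomic polynomial. Given primes $p_0,\dots,p_m$, let
$Z(\mathcal T)$ be the result of knot surgery on each $T_j$ with the knot
$K(p_j)$. By Theorem~\ref{homeo}, applied to one torus at a time, $Z(\mathcal T)$
is homeomorphic to $Z$ and $q:Z(\mathcal T)\to Z$ is a homotopy equivalence.

The next proof combines two known devices: passing to finite covers, as in
\cite{FS2}, and unique factorization of Seiberg--Witten polynomials, as in
\cite{Su}.

\begin{thm}\label{rigid}
Let $Z$ be a closed symplectic $4$-manifold with $b^+>1$ and nonzero signature.
Assume that $\pi=\pi_1(Z)$ is residually finite and has a finite classifying
space. Let $p_0,\dots,p_m$ be distinct primes, larger than a constant which depends
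only on $Z$. If $\mathcal T$ and $\mathcal T'$ are admissible and $Z(\mathcal T)$
is diffeomorphic to $Z(\mathcal T')$, then there are an automorphism $\alpha$ of
$\pi$, an $\alpha$-linear automorphism $\Phi$ of $\pi_2(Z)$, and elements
$u_j\in\pm\pi$ such that
\begin{equation}\label{eq:rigid}
\alpha\big(\la(y,t_j)\big)=\la(\Phi y,t'_j)\,u_j
\qquad\mbox{for all } y\in\pi_2(Z) \mbox{ and all } j.
\end{equation}
\end{thm}

\begin{proof}
We first choose the constant. Since $\pi$ has a finite classifying space,
Schanuel's lemma shows that $\pi_2(Z)$ is a finitely generated $\Z[\pi]$-module.
Represent generators $y_1,\dots,y_l$ by generically immersed spheres. A lift of
such a sphere to a finite cover $Z_N$ has the same normal Euler number and no more
double points. After resolving the double points and adding a trivial handle, we
get an imbedded surface whose genus and self-intersection are bounded independently
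of $N$. The manifold $Z_N$ is symplectic with $b^+>1$. So by Theorem~\ref{adj}
there is a number $C\ge1$, independent of $N$, such that
\begin{equation}\label{eq:bound}
|\kappa\cdot g\bar y_i|\le C
\end{equation}
for all basic classes $\kappa$ of $Z_N$, all $g$ and all $i$. We require $p_j>C+1$.

A diffeomorphism $Z(\mathcal T)\to Z(\mathcal T')$ preserves orientation, because
the signature is nonzero. Through the maps $q$ it induces $\alpha$ and $\Phi$ with
$\la(\Phi y,\Phi x)=\alpha(\la(y,x))$. Let $N$ be any characteristic subgroup of
finite index in $\pi$. The diffeomorphism lifts to the covers associated to $N$,
and these are obtained from $Z_N$ by knot surgery on all the lifts of the tori. By
(iii) the class of each lift is primitive in $A(Z_N)$. Therefore Theorem~\ref{FS}
applies, and the lifted diffeomorphism takes
\begin{equation}\label{eq:prod}
SW_{Z_N}\prod_{i}\prod_{g\in\pi/N}\psi_{p_i}(e^{g\bar t_i})^2
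\qquad\mbox{to}\qquad
SW_{Z_N}\prod_{i}\prod_{g\in\pi/N}\psi_{p_i}(e^{g\bar t'_i})^2,
\end{equation}
up to a unit of $\Z[A(Z_N)]$. Both products are nonzero by Theorem~\ref{adj}.

Fix $j$ and put $x=\Phi t_j$. By (iii), $\bar x$ has intersection number one with
a spherical class. So $\bar x$ is primitive, and $\psi_{p_j}(e^{\bar x})$ is a
prime of the unique factorization domain $\Z[A(Z_N)]$. It divides the second
product in (\ref{eq:prod}). We claim that it does not divide $SW_{Z_N}$. Indeed,
$\bar x\cdot g\bar y_i\neq0$ for some $g$ and $i$. Newton polytopes add under
multiplication, so if it divided $SW_{Z_N}$ there would be two basic classes of
$Z_N$ whose values on $g\bar y_i$ differ by at least $2(p_j-1)>2C$. This
contradicts (\ref{eq:bound}). Hence $\psi_{p_j}(e^{\bar x})$ is a unit times some
$\psi_{p_i}(e^{g\bar t'_i})$. Comparing Newton polytopes gives $i=j$ and
$\bar x=\pm g\bar t'_j$. Thus there is $u_N\in\pm\pi/N$ with
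\begin{equation}\label{eq:modN}
\la(y,x)=\la(y,t'_j)\,u_N\quad\mbox{in }\Z[\pi/N],\quad\mbox{for all }y\in\pi_2(Z).
\end{equation}

Choose $y_*$ with $\la(y_*,t'_j)=1$ and set $u_j=\la(y_*,x)\in\Z[\pi]$. By
(\ref{eq:modN}), $u_j$ reduces to $u_N$ for every $N$. Since $\pi$ is finitely
generated and residually finite, any finite subset of $\pi$ injects into $\pi/N$
for some characteristic $N$ of finite index. Applied to the support of $u_j$, this
gives $u_j\in\pm\pi$. Applied to the support of $\la(y,x)-\la(y,t'_j)u_j$, it shows
that this difference is zero. Replacing $y$ by $\Phi y$ gives (\ref{eq:rigid}).
\end{proof}

For an admissible list $\mathcal T$ and $j\ge1$ define
$$\Gamma_j(\mathcal T)=\{\,h\in\pi \;|\; \la(y,t_0)=0 \mbox{ and }
\la(y,t_j)=h-1 \mbox{ for some } y\in\pi_2(Z)\,\}.$$
Changing the lift of $T_j$ conjugates this set. In the situation of
Theorem~\ref{rigid} write $u_j=\epsilon g$ with $\epsilon=\pm1$. Then
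$y\mapsto \epsilon g\,\Phi y$ permutes the classes with $\la(y,t_0)=0$, and
$\la(\epsilon g\,\Phi y,t'_j)=g\,\alpha(\la(y,t_j))\,g^{-1}$. Therefore
\begin{equation}\label{eq:conj}
\alpha\big(\Gamma_j(\mathcal T)\big)\ \mbox{ is conjugate to }\ \Gamma_j(\mathcal T')
\quad\mbox{for each } j\geq 1 .
\end{equation}
We will now construct tori for which these sets are prescribed subgroups.

\subsection{Curves indexed by words}

Let $Q=\langle x_1,\dots,x_{n-1}\;|\;\mathcal R\rangle$ be a finite presentation.
After adding redundant generators we may assume $n\ge3$. Let $F$ be the free group
on $x_1,\dots,x_n$, which has one extra generator $x_n$. Following Mihailova
\cite{Mi}, let $H\subset F\times F$ be the subgroup generated by the elements
$(x_i,x_i)$ for $1\le i\le n$ and $(r,1)$ for $r\in\mathcal R$. Call these
generators $h_1,\dots,h_s$. The subgroup $H$ consists of the pairs $(u,v)$ such
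that $uv^{-1}$ lies in the normal closure of $\mathcal R$.

Let $e_1,\dots,e_k\in F$ be the elements $x_i$, the elements $x_ix_j$ with $i<j$,
and $x_1x_2x_3$. They will be used to control the automorphism $\alpha$.

\begin{lem}\label{inner}
A homomorphism $\beta:F\to F$ which takes each $e_j$ to a conjugate of $e_j^{\pm1}$
is an inner automorphism.
\end{lem}

\begin{proof}
Say $\beta(x_i)$ is conjugate to $x_i^{\epsilon_i}$. Abelianizing the condition on
$x_ix_j$ shows that all $\epsilon_i$ have a common value $\epsilon$. On the Cayley
tree of $F$ the elements $\beta(x_i)$ have translation length $1$, and the products
$\beta(x_i)\beta(x_j)$ have translation length $2$. If two of the axes were
disjoint, the product would have translation length at least $4$. So the axes meet
pairwise, and hence they have a common vertex $g$. Then
$g^{-1}\beta(x_i)g=x_i^{\epsilon}$ for all $i$. Finally $\epsilon=1$, because
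$x_1^{-1}x_2^{-1}x_3^{-1}$ is not conjugate to $(x_1x_2x_3)^{\pm1}$.
\end{proof}

We build a closed oriented surface $S$ together with a map to the classifying space
of $F\times F$. For a finitely generated subgroup $L\subset F\times F$, a
{\it summand of type $L$} is an oriented surface with one boundary circle, together
with a map which sends the boundary to the base point and has image $L$ on $\pi_1$.
To get one, use one handle for each generator of $L$. Send one curve of the handle
to the generator and the dual curve to $1$.

Start with a torus, mapped to the base point. Draw four parallel essential circles
$z_0,z_1,z_2,z_3$ on it, and a simple loop $a$ which crosses each $z_i$ once, at a
point $q_i$. The circles cut the torus into four annuli. In these annuli, away from
$a$, replace some disks by summands to obtain the following four regions:
\begin{itemize}
\item $S_1$, between $z_0$ and $z_1$, has a summand of type $F\times1$;
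\item $S_2$, between $z_1$ and $z_2$, has a summand of type $1\times F$;
\item $S_3$, between $z_2$ and $z_3$, has a summand of type $H$;
\item $S_0$, between $z_3$ and $z_0$, has a summand of type $F\times F$, a summand
$O_j$ of type $\langle(e_j,1)\rangle$ for each $j$, and a genus one summand $O$ on
which the map is constant.
\end{itemize}
This is the surface $S$. Write $\rho(\ell)\in F\times F$ for the image of a path
$\ell$ whose ends map to the base point. In particular we have a surjection
$\rho:\pi_1(S,q_0)\to F\times F$. Write $a=a_1a_2a_3a_0$ with $a_i\subset S_i$.

Let $c,d\subset O$ be simple closed curves which cross once. Fix an annulus
$d\times[0,1]$ around $d$. Call an immersed loop in $S$ {\it transverse} if it
meets this annulus in a single arc $\{pt\}\times[0,1]$, traversed once in the
positive direction. We may assume that $c$ is transverse.

Call a connected subsurface $V\subset S$ {\it good} if its boundary consists of $c$
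and one more curve $\gamma_V$, where $\gamma_V$ is transverse and lies in
$\ker\rho$, and if moreover $S-V$ is connected and its fundamental group maps onto
$F\times F$. We use two kinds of good subsurfaces. All the bands below lie in the
part of $S_0$ which maps to the base point, and they miss $d\times[0,1]$.

For $1\le j\le k$, let $V_j$ be a one-sided collar of $c$, joined by a band to
$O_j$. Then $V_j\subset S_0$ and $\rho(\pi_1V_j)=\langle(e_j,1)\rangle$.

Let $V_*$ be the union of $S_3$ and a thin strip along $a_0a_1a_2$, with a band
joining the strip to a one-sided collar of $c$. The curve $\gamma_{V_*}$ is a band
sum of $z_2$, $z_3$ and a parallel copy of $c$, so it lies in $\ker\rho$.

We move $V_*$ by pushing boundary circles. Cap off $z_1$ in $S_1$ with a disk, and
drag the disk around a loop. This gives a diffeomorphism of $S_1$ which is the
identity near the boundary. On the capped surface it is isotopic to the identity
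rel $z_0$, so it does not change the value of $\rho$ on loops based at $q_0$. It
adds the dragging loop to the arc $a_1$. So for each $i$ we can choose such a
diffeomorphism $P_1(x_i)$ with $\rho(P_1(x_i)a_1)=(x_i^{-1},1)$. As $F$ is free,
these choices extend to a homomorphism $P_1:F\to \mathrm{Diff}(S)$ with support in
$S_1$. Dragging $z_2$ in $S_2$ gives in the same way a homomorphism $P_2$ with
support in $S_2$, which preserves $\rho$ on loops in $S_2$ based at $q_1$. By
induction on word length,
$$\rho\big(P_1(u)a_1\big)=(u^{-1},1),\qquad \rho\big(P_2(v)a_2\big)=(1,v^{-1}).$$
Finally, by dragging $z_2$ in $S_3$ we get diffeomorphisms $D_1,\dots,D_s$ with
support in $S_3$, which preserve $\rho$ on loops in $S_3$ based at $q_3$, and
satisfy $\rho(D_ia_3)=h_i$. By Moser's theorem we may assume that all these
diffeomorphisms preserve an area form $\omega_S$. For $h_i=(b_i,b'_i)$ put
$$\varphi_i=P_1(b_i)\,P_2(b'_i)\,D_i,$$
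and let $G\subset\mathrm{Diff}(S)$ be the group generated by
$\varphi_1,\dots,\varphi_s$. It fixes $S_0$ pointwise. For a word $w$ in
$x_1,\dots,x_{n-1}$ put
$$V_w=P_1(wx_n)\,V_*,\qquad H_w=\langle H,\ (wx_n,1)\rangle .$$

\begin{lem}\label{surface}
\begin{itemize}
\item[(a)] $\rho\circ\varphi_*=\rho$ on $\pi_1(S,q_0)$ for all $\varphi\in G$.
\item[(b)] $V_w$ is good and $\rho(\pi_1V_w)=H_w$.
\item[(c)] If $w=w'$ in $Q$, then $\varphi(V_w)=V_{w'}$ for some $\varphi\in G$.
\item[(d)] If $H_w\cap(F\times1)=H_{w'}\cap(F\times1)$, then $w=w'$ in $Q$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The group $\pi_1(S,q_0)$ is generated by loops in $S_0$, loops in $S_1$, loops
$a_0^{-1}\ell a_0$ with $\ell\subset S_3$, loops $a_1\ell a_1^{-1}$ with
$\ell\subset S_2$, and $a$. On the first three kinds $\varphi_i$ preserves $\rho$
by construction. On the fourth kind it conjugates an element of $1\times F$ by an
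element of $F\times1$, which has no effect. Finally
$\rho(\varphi_ia)=(b_i^{-1},1)(1,b_i'^{-1})\,h_i=1=\rho(a)$.

(b) The diffeomorphism $P_1(wx_n)$ changes only the part of the strip which runs
through $S_1$. So $\gamma_{V_w}$ is again a transverse band sum of curves in
$\ker\rho$, and $S-V_w$ still contains the summand of type $F\times F$. The group
$\pi_1V_w$ is generated by $\pi_1S_3$, by $c$, and by the image of $a$. The last
loop is mapped by $\rho$ to $((wx_n)^{-1},1)$.

(c) We have $(w'w^{-1},1)\in H$. Write this element as a word in the $h_i$, and let
$\varphi$ be the same word in the $\varphi_i$. Diffeomorphisms with disjoint
supports commute, so $\varphi=P_1(w'w^{-1})P_2(1)D$ with $D$ supported in $S_3$.
Since $D(V_w)=V_w$, we get $\varphi(V_w)=P_1(w'x_n)V_*=V_{w'}$.

(d) The group $H_w\cap(F\times 1)$ is the normal closure of
$\mathcal R\cup\{wx_n\}$ in $F$. This is the kernel of the map $F\to Q$ which is
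the quotient map on $x_1,\dots,x_{n-1}$ and sends $x_n$ to $w^{-1}$. If it contains
$w'x_n$, then $w'=w$ in $Q$.
\end{proof}

\subsection{The manifolds $X_w$}

We now put $S$ inside a symplectic $4$-manifold, so that $\ker\rho$ is killed and
the elements of $G$ extend to diffeomorphisms. The way we kill loops is that of
Gompf \cite{Go}.

Let $B_0$ be a closed oriented surface of genus $s+1$. Let $E_0\to B_0$ be the flat
$S$-bundle whose holonomy is $\varphi_i$ around one curve of the $i$-th handle, for
$i\le s$, and is trivial around the other standard generators. Let $B=B_0\#T^2$,
and let $E\to B$ be the extension of $E_0$ by the product bundle over the new
handle. Choose a nonseparating annulus $A_1=S^1\times[0,2]$ in the new handle, and
another one $A_2=S^1\times[0,2]$ in the last handle of $B_0$. Use coordinates
$(\theta,z)$ on both. The bundle is a product over each of them.

Choose an area form $\omega_B$ and a closed $1$-form $\eta$ on $B$ which restrict
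to $d\theta\wedge dz$ and $d\theta$ on both annuli. Let $\xi=\chi(\tau)\,d\tau$ on
$d\times[0,1]$, where $\tau$ is the second coordinate and $\chi$ is a bump function
which is positive exactly on $(0,1)$. Extend $\xi$ by zero to $S$. The holonomy
preserves $\omega_S$ and $\xi$, so
$$\omega=\omega_S+\omega_B+\eta\wedge\xi$$
is a closed form on $E$. It is symplectic, since
$\omega^2=2\,\omega_S\wedge\omega_B$.

Every transverse loop $r:S^1\to S$ gives a symplectic torus of square zero near any
prescribed interior level $z=\zeta$ of $S\times A_1$ or $S\times A_2$. To see this,
choose a function $f$ on $S^1$ with $df>0$ except on the middle third of the arc
which crosses $d\times[0,1]$. Scale $f$ down until $df+r^*\xi>0$ everywhere. The
torus
$$\{(r(\sigma),\theta,\zeta+f(\sigma))\;|\;\sigma,\theta\in S^1\}$$
is imbedded, because $f$ is injective outside that arc. The form $\omega$ restricts
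to $d\theta\wedge(df+r^*\xi)$ on it. If $r$ is simple, this torus is a small
perturbation of $r\times S^1\times\{\zeta\}$.

Since $F\times F$ is finitely presented, $\ker\rho$ is normally generated by $c$,
$d$ and finitely many loops $\ell$ outside $O$. Replacing them by $c$, $cd$ and the
$c\ell$, we get transverse normal generators. Let $R_1,R_2,\dots$ be the
corresponding tori, placed near distinct levels of $S\times A_2$. Let
$R_0\subset S\times A_1$ be the torus given by $c$, near the level $3/2$. Define $Z$
to be the symplectic fiber sum of $E$ with one copy of $E(1)$ along each $R_i$.
Along $R_0$ we choose the gluing so that the $\theta$-circle is a vanishing cycle
of $E(1)$.

The manifold $Z$ contains the product $M=S\times S^1\times[0,1]\subset S\times A_1$.
Fix distinct levels $\zeta_0,\dots,\zeta_{k+1}\in(0,1)$, and for each word $w$ let
$\mathcal T_w=(T_0,\dots,T_{k+1})$, where
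$$T_0=c\times S^1\times\{\zeta_0\},\qquad
T_j=\gamma_{V_j}\times S^1\times\{\zeta_j\}\quad(1\le j\le k+1),$$
and $V_{k+1}$ stands for $V_w$. We give these tori their product framings, and mark
the $\theta$-circles. Only the last torus depends on $w$. All of them are
homologous to $T_0$, and all are symplectic after a small isotopy.

\begin{lem}\label{Z}
\begin{itemize}
\item[(a)] $\pi=\pi_1(Z)=F\times F\times\Lambda$, where $\Lambda$ is the free
product of $\Z*\Z$ and a surface group. The inclusion of a fiber $S$ induces $\rho$.
\item[(b)] $\mathcal T_w$ is admissible, and $Z$ satisfies the hypotheses of
Theorem~\ref{rigid}.
\item[(c)] $\Gamma_j(\mathcal T_w)$ is conjugate to $\rho(\pi_1V_j)$ for
$1\le j\le k+1$.
\item[(d)] For each $\varphi\in G$, the map $\varphi\times\id$ of $M$ extends to a
diffeomorphism of $Z$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The holonomy fixes $q_0$, so $\pi_1(E)=\pi_1(S)\rtimes\pi_1(B)$. The fiber sums
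kill $\ker\rho$ and the cores of $A_1$ and $A_2$. By Lemma~\ref{surface}(a),
$\pi_1(B)$ acts trivially on the quotient $F\times F$. The quotient of $\pi_1(B)$
by the two cores is $\Lambda$.

(b) The surface $B-S^1\times(0,1)$ is connected and contains $A_2$. So the same
calculation shows that a loop $\ell\in\ker\rho$, placed in a fiber of either
component of $\partial M$, is null-homotopic in $Z-\mathrm{int}\,M$. Capping off the
annulus $\ell\times\{pt\}\times[0,1]$ there, we get a singular sphere $y_\ell$. Its
intersections with the tori $T_j$ are exactly the intersections of $\ell$ with the
curves $c$ and $\gamma_{V_j}$.

Condition (i) follows from (a). The sphere $y_d$ meets each $T_j$ once, so a
translate of $\pm y_d$ gives (iii). For (ii), note that $T_0,\dots,T_{k+1},R_0$ are
the products of the $\theta$-circle with the components of a link in
$S\times[0,2]$. Join the component for $T_j$ to the component for $R_0$ by an arc
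in the exterior of this link. The product of this arc with the $\theta$-circle,
together with a vanishing disk in $E(1)$, is the required disk.

By (a), $\pi$ is residually finite and has a finite classifying space. The holonomy
of $E$ extends over a handlebody bounded by $B$, so $E$ has signature zero, and $Z$
has negative signature. Take a fiber $S$ away from $A_1\cup A_2$, and a section
$\{pt\}\times B$ through a generic point of $S_0$. Both lie in $Z$, they meet once,
and they miss $T_0$. As $[T_0]\ne0$ by (iii), the classes $[S]$ and $[T_0]$ span an
isotropic plane. Hence $b^+(Z)>1$.

(c) Let $V=V_j$ and $L=\rho(\pi_1V)$, with the base point on $\gamma_V$. Let $t_j$
be the lift of $T_j$ through the lifted base point. There is a map
$V\times S^1\to M$ whose boundary is $T_j-T_0$ and whose image on fundamental groups
in $\pi$ is $L$. It lifts to a proper map from the $L$-cover of $V\times S^1$ to the
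universal cover of $Z$. Thus, for a suitable lift $t_0$, the locally finite cycle
$\sum_{h\in L}h(t_j-t_0)$ is a boundary. If $\la(y,t_0)=0$, it follows that
$\sum_{h\in L}y\cdot ht_j=0$. In other words, the coefficients of $\la(y,t_j)$ at the
elements of $L$ add up to zero. So $\la(y,t_j)=h-1$ forces $h\in L$.

Conversely let $h\in L$. Let $\ell$ be a loop which first runs inside $V$ and
represents $h$, and then runs outside $V$ and represents $h^{-1}$. This is possible
since $V$ is good. Then $\ell\in\ker\rho$, it misses $c$, and it crosses $\gamma_V$
twice, in opposite directions. The two crossings of its lift lie on lifts of $T_j$
which differ by $h$. Hence $\la(y_\ell,t_0)=0$ and $\la(y_\ell,t_j)=\pm(h-1)$, so
$h\in\Gamma_j(\mathcal T_w)$.

(d) Let $\Delta\subset B_0$ be the disk at which the new handle was attached. Drag
$\Delta$ around a loop with holonomy $\varphi_i$, by an isotopy of $B_0$ which is
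supported away from $A_2$ and ends with the identity on $\Delta$. Lift the isotopy
to $E_0$ using the flat connection. For one of the two directions of the loop, the
final map is $\varphi_i\times\id$ over $\Delta$. Extend it over the new handle by
$\varphi_i\times\id$. The resulting diffeomorphism of $E$ is the identity over
$A_2$. It is also the identity near $R_0$, since $\varphi_i$ fixes $S_0$. So it
extends over the copies of $E(1)$ by the identity. The general case follows by
composition.
\end{proof}

Now fix primes $p_0,\dots,p_{k+1}$ as in Theorem~\ref{rigid}, and define
$$X_w=Z(\mathcal T_w).$$
The first $k+1$ surgeries do not depend on $w$. So all the $X_w$ come from one
symplectic manifold by a single knot surgery, with the same knot, along homologous
symplectic tori.

\begin{thm}\label{main}
Let $Q$ be a finitely presented group. The closed symplectic $4$-manifolds $X_w$,
indexed by the words in the generators of $Q$, are all homeomorphic and have the
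same Seiberg--Witten polynomial. A smooth triangulation of $X_w$ can be computed
from $w$. Moreover
$$X_w \mbox{ is diffeomorphic to } X_{w'}\quad\Longleftrightarrow\quad
w=w' \mbox{ in } Q.$$
\end{thm}

\begin{proof}
The manifolds are symplectic because the tori are symplectic and the knots are
fibered. They are homeomorphic to $Z$ by Theorem~\ref{homeo}. Their Seiberg--Witten
polynomials agree by Theorem~\ref{FS}, since all the tori are homologous.

Let $J$ be a small interval around $\zeta_{k+1}$. The manifold $X_w$ is the union of
two pieces which do not depend on $w$. One is the part outside
$S\times S^1\times J$. The other is $S\times S^1\times J$, surgered along
$\gamma_{V_*}\times S^1\times\{\zeta_{k+1}\}$. They are glued by
$P_1(wx_n)\times\id$ along both boundary components. Fix compatible triangulations
of the two pieces and of the mapping cylinders of the maps
$P_1(x_i)^{\pm1}\times\id$ of $S\times S^1$. Stacking these cylinders according to
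the letters of $wx_n$ gives a triangulation of $X_w$.

Suppose that $w=w'$ in $Q$. By Lemma~\ref{surface}(c) and Lemma~\ref{Z}(d) there is
a diffeomorphism of $Z$ which equals $\varphi\times\id$ on $M$, where
$\varphi(V_w)=V_{w'}$ and $\varphi$ fixes $S_0$. It is the identity near
$T_0,\dots,T_k$, and it takes the last torus of $\mathcal T_w$ to that of
$\mathcal T_{w'}$, respecting both circle factors and the framing. So $X_w$ is
diffeomorphic to $X_{w'}$.

Conversely, suppose that $X_w$ is diffeomorphic to $X_{w'}$, and let $\alpha$ be
given by Theorem~\ref{rigid}. By (\ref{eq:conj}) and Lemma~\ref{Z}(c), $\alpha$
takes each cyclic group $\langle(e_j,1)\rangle$ to a conjugate of itself, and it
takes $H_w$ to a conjugate of $H_{w'}$. The first factor $F$ is normal in $\pi$, and
its generators are among the $e_j$. So $\alpha$ maps this factor into itself, and by
Lemma~\ref{inner} it acts on it as an inner automorphism. The intersections of $H_w$
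and $H_{w'}$ with this factor are normal in $\pi$, so they are equal. By
Lemma~\ref{surface}(d), $w=w'$ in $Q$.
\end{proof}

In dimension four a PL structure determines the smooth structure up to
diffeomorphism, so in the following statement smooth manifolds are given to an
algorithm as triangulations.

\begin{cor}\label{cor}
There is a closed symplectic $4$-manifold $X$ with the following properties. Let
$\mathcal E$ be the class of smooth manifolds which are homeomorphic to $X$ and
admit a symplectic structure.
\begin{itemize}
\item[(a)] No algorithm decides whether a given member of $\mathcal E$ is
diffeomorphic to $X$.
\item[(b)] For every recursively enumerable equivalence relation $\sim$ on $\N$
there is a computable sequence $X(i)\in\mathcal E$ such that $X(i)$ is diffeomorphic
to $X(j)$ if and only if $i\sim j$.
\item[(c)] Let $I_1,I_2,\dots$ be integer valued diffeomorphism invariants of the
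members of $\mathcal E$, such that $I_i(Y)$ is a computable function of $i$ and $Y$.
Then infinitely many pairwise nondiffeomorphic $Y\in\mathcal E$ satisfy
$I_i(Y)=I_i(X)$ for all $i$.
\end{itemize}
\end{cor}

\begin{proof}
The group theory here is standard; compare \cite{Ml}. Let $\sim_e$ be the
equivalence relation generated by the $e$-th recursively enumerable set of pairs.
Consider the group with generators $g_{e,i}$ and relations $g_{e,i}=g_{e,j}$ for
$i\sim_e j$. It is recursively presented, and it is free on the set of all the
equivalence classes. By the Higman--Neumann--Neumann and Higman imbedding theorems
\cite[Chapter IV]{LS}, it imbeds in a finitely presented group $Q$, so that the
image of $g_{e,i}$ is a computable word $w_{e,i}$. Apply Theorem~\ref{main} to $Q$,
and let $X$ be the manifold of the empty word. Then $X(i)=X_{w_{e,i}}$ gives (b).
Some $\sim_e$ is not recursive, so $Q$ has unsolvable word problem, which gives (a).

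For (c), let $\mathcal A$ be the set of words $w$ with $I_i(X_w)=I_i(X)$ for all
$i$. Its complement is recursively enumerable. So is the set of words representing
any given element of $Q$. If the words of $\mathcal A$ represented only finitely
many elements of $Q$, we could therefore enumerate all the words which are
nontrivial in $Q$. This would solve the word problem.
\end{proof}

\begin{rem}
Isomorphism of finitely presented groups, and PL homeomorphism of closed manifolds
of all dimensions, are recursively enumerable relations. By (b), each of these
problems reduces to the classification of smooth structures on the one topological
manifold underlying $X$.
\end{rem}

\begin{rem}
The proof of Theorem~\ref{rigid} uses the fact that a diffeomorphism matches the
polynomials of all the covers by a single map of $\pi_2$. It is not enough to
compare the covers one at a time. Take for $Q$ Higman's infinite group with no
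nontrivial finite quotient, and let $N\subset\pi$ be characteristic of finite index.
Every word $w$ agrees in $\pi/N$ with a word $w'$ which is trivial in $Q$. Since
$\gamma_{V_w}$ is a band sum of three fixed curves, the classes of the lifts of
$T_{k+1}$ in $Z_N$ depend only on the image of $w$ in $\pi/N$. So $(X_w)_N$ and
$(X_{w'})_N$ have the same Seiberg--Witten polynomial, and $X_{w'}$ is diffeomorphic
to the manifold of the empty word. We get infinitely many homeomorphic, pairwise
nondiffeomorphic symplectic manifolds which are not distinguished by the
Seiberg--Witten polynomial of any characteristic finite cover.
\end{rem}

\begin{rem}
The undecidability comes from the membership problem for subgroups of $F\times F$,
which enters through the $\Z[\pi]$-module $\pi_2$. The method therefore says nothing
when $\pi$ is trivial. We do not know whether Corollary~\ref{cor}(a) holds for some
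simply connected $X$.
\end{rem}

\end{document}
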